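# Shortest Paths, Assignment and Maximum Flow with Real Data in Deterministic Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve minimum-cost flow on $m$ arcs in deterministic $m^{1+o(1)}$ time when either the costs, or the capacities and demands, are arbitrary reals, and the other data are polynomially bounded integers. Real numbers are only added, subtracted and compared. This gives deterministic, strongly polynomial, almost-linear algorithms for maximum flow, the assignment problem, and shortest paths with negative weights.

## 1. Introduction

Minimum-cost flow with polynomially bounded integer data takes $m^{1+o(1)}$ time [1, 2]. These algorithms depend on the bit length of the input and do not apply to real data. To our knowledge, the best previous bounds for real data on $n$ vertices and $m$ arcs are as follows.

- **Negative-weight shortest paths.** Fineman [3] broke the $O(mn)$ Bellman–Ford bound with $\tilde O(mn^{8/9})$ time, and Huang, Jin and Quanrud [4] obtained $\tilde O(mn^{4/5})$. Further work led to $n^{2+o(1)}$ [5, 6] and then to $m^{1+o(1)}$, by Hair, Li, Li and Zhang [7]. All these algorithms are randomized. The deterministic bound remained $O(mn)$, except in very dense graphs, where $O(n^{2.993})$-time all-pairs algorithms apply [8].
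- **Assignment.** The Hungarian method takes $O(mn+n^2\log n)$ time, by Fredman and Tarjan [9].
- **Maximum flow.** Up to logarithmic factors, the best general bound is $O(mn)$, by Orlin [10] and King, Rao and Tarjan [11]. Dadush, Orlin, Sidford and Végh [12] improve it on special classes of networks.

We show that none of these problems is harder for real data than for small integers, up to a factor $m^{o(1)}$. We assume throughout that there are no isolated vertices.

**Theorem 1.** Minimum-cost flow with finite capacities can be solved deterministically in $m^{1+o(1)}$ time in each of the following cases.

(a) Costs are real, and capacities and demands are integers bounded by $m^{O(1)}$.

(b) Capacities and demands are real, and costs are integers bounded by $m^{O(1)}$.

**Corollary 2.** The following can be computed deterministically in $m^{1+o(1)}$ time:

1. single-source shortest paths, or a negative cycle, with real weights;
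2. a minimum-weight perfect matching in a bipartite graph with real weights;
3. a maximum flow and a minimum cut in a directed graph with real capacities.

The model is a word RAM with real registers that support only addition, subtraction and comparison. Every real we compute is an integer combination of the inputs with coefficients of $\mathrm{polylog}(m)$ bits. The algorithms are therefore strongly polynomial. We do not handle real costs and real capacities simultaneously.

**Method.** We keep a positive vector $z$ approximately centered for a logarithmic barrier, while repeatedly doubling a scale that multiplies the real data. When a coordinate of $z$ becomes large, its dual variable is known to vanish and the coordinate is removed. There are $\tilde O(m)$ relevant scales, so the average scale must cost $m^{o(1)}$. Two new ingredients achieve this.

- The change from one scale to the next can be replaced by an equivalent sparse vector of small integers. The total support of these vectors is $m^{1+o(1)}$ (Sections 4 and 7).
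- A $k$-sparse change can be applied in time $m^{o(1)}$ times the sum of $k$ and the resulting decrease of the barrier (Section 6). The barrier has only $O(m\log m)$ room to fall.

Fixing variables and skipping idle scales go back to Tardos [13] and Orlin [14]. Our centering steps are those of the $\ell_1$ interior point method [1, 15, 16].

## 2. Tools

All tools below are deterministic and receive only $O(\log m)$-bit data. Let $\gamma_0=m^{o(1)}$ bound all their approximation factors. The dynamic structures take $m^{1+o(1)}$ time to initialize and $m^{o(1)}$ amortized time per edge insertion or deletion. We rebuild them after every $m$ operations, so the number of operations is not restricted. Products and quotients of vectors are coordinatewise.

**(T1) Integer flows** [2]. An integer minimum-cost flow instance with $N$ arcs can be solved, with integral optimal flow and potentials, in $Nm^{o(1)}$ time.

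**(T2) Distances** [17, Theorems 1.1 and 1.2]. In a dynamic undirected graph with positive lengths, one can query $\gamma_0$-approximate distances in $m^{o(1)}$ time and list a corresponding path in $m^{o(1)}$ time per edge. Given $k$ terminals, one can construct in $km^{o(1)}$ time a graph in which each terminal distance is between $1$ and $\gamma_0$ times its true value.

**(T3) Tree cut sparsifier** [16]. For a dynamic capacitated undirected graph, one can maintain a capacitated tree containing its vertices. For any two disjoint vertex sets, their minimum cut in the tree is between $1$ and $\gamma_0$ times their minimum cut in the graph.

**(T4) Expander hierarchy** [18]. For a dynamic simple unweighted graph, one can maintain a laminar family of vertex sets, of depth $O(\log m)$, whose maximal members are the connected components. The members $X$ and their edge boundaries $\partial X$ are explicit, as vertices and incident edges of contracted graphs. For every vertex set $Q$, some subfamily with $\sum|\partial X|\le\gamma_0|\partial Q|$ separates every vertex of $Q$ from every vertex outside $Q$.

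**(T5) Minimum ratio.** Let $W$ be the cycle space [15, Section 3, including Theorem 3.6] or the cut space [16, Definition 5.2 and Theorem 5.4] of a dynamic graph with lengths $\ell>0$ and gradients $g$. Fix $r,\varepsilon_0>0$. There is a structure with the following properties.

- Whenever some nonzero $w'\in W$ has $\langle g,w'\rangle\le-r\|\ell w'\|_1$, it implicitly exhibits a closed walk or cut $w\in W$ with integer entries bounded by $\gamma_0$. It returns $\langle g,w\rangle$ and a number $\mathrm{len}(w)\ge\|\ell w\|_1$ such that $\langle g,w\rangle\le-r\,\mathrm{len}(w)/\gamma_0$.
- It stores a vector whose entries can be queried, and can add $sw$ to it for $0<s\le1/\mathrm{len}(w)$.
- It reports every arc whose entry has changed by $\varepsilon_0/\ell_e$ since that arc was last reported or updated. At a rebuild we report all arcs.

The amortized time and number of reports per operation are $m^{o(1)}/\varepsilon_0$.

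**(T6) Expanders.** For $\xi\ge1/\mathrm{polylog}(m)$, an $N$-edge multigraph can be partitioned in $Nm^{o(1)}$ time into clusters of conductance $m^{-o(1)}$, with at most $\xi N$ edges between clusters [19]. In a graph of conductance $\phi$, any unit demand pairs that involve each vertex $v$ at most $D\deg(v)$ times have a fractional routing of congestion $O(D\log m/\phi)$ [20].

## 3. A common linear program

Let $G$ be a connected digraph with arc set $E$, where $|E|\le m$. We take $m$ to be a large power of two. Write $By$ for the vector of differences of vertex potentials $y$ along the arcs.

Let $W\subseteq\mathbb R^E$ be the cut space $\{By\}$ or its orthogonal complement, the cycle space. For $b\in\mathbb R^E$ and polynomially bounded $d\in\mathbb Z^E$, consider
$$
\text{(P)}\ \ \min\{\langle d,p\rangle: p\in b+W,\ p\ge0\},\qquad
\text{(D)}\ \ \min\{\langle b,x\rangle: x\in d+W^\perp,\ x\ge0\}.
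$$
These programs are dual: feasible $p$ and $x$ are both optimal exactly when $\langle p,x\rangle=0$.

Call the instance *paired* if the following hold.

- (D) is feasible.
- $E$ is partitioned into pairs $\{e,e'\}$ with $\mathbf 1_e+\mathbf 1_{e'}\in W$.
- If $W$ is the cut space, the underlying undirected graph is simple. If $W$ is the cycle space, some root has an arc to every other vertex.

Then $x_e+x_{e'}=d_e+d_{e'}$ on (D). So (D) is bounded, and both programs have optima.

**Theorem 3.** For a paired instance, an integral optimum of (D) can be found deterministically in $m^{1+o(1)}$ time.

Sections 4–7 prove Theorem 3. We first derive the main results from it.

**Proof of Theorem 1.** Treat loops and connected components separately. Replace each arc $e=(v,w)$, of capacity $u_e$ and cost $c_e$, by a new node with incoming arcs from $v$ and from $w$. Give these arcs costs $(c_e,0)$, and encode a flow value $f_e$ by the values $(f_e,u_e-f_e)$.

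*(a)* Find a feasible integer flow by (T1), and let $d$ be its encoding. Let $b$ be the cost vector and $W$ the cut space. Pair the two arcs at each new node. Then (D) is the given problem.

*(b)* The encoded problem is uncapacitated, with real demands, integer costs $d$, and no negative cycle. Any such problem can be made paired as follows. Add a root with an arc to every vertex, and then add a reverse partner for every arc. Give all added arcs a cost exceeding the sum of the absolute original costs. Let $W$ be the cycle space, and let $b$ place each demand on its root arc.

No negative cycle is created. By cycle decomposition, optimal flows avoid the added arcs if the original problem is feasible.

Theorem 3 gives an optimal $x$. The optimal flows are exactly the feasible flows in $G'=\{e:x_e=0\}$. We delete arcs from $G'$, preserving feasibility, until it is a forest. The flow on a forest is found by summing demands. The use of disjoint cycles below is in the spirit of [21].

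Suppose the undirected multigraph $G'$ has cycle rank $r>0$. We find $r/m^{o(1)}$ edge-disjoint cycles. Repeatedly remove vertices of degree at most one and suppress vertices of degree two, and output the components that are single cycles. The rest has $n'$ vertices and $m'\ge 3n'/2$ edges.

Scan these edges while maintaining an initially empty graph with (T2). If the estimated distance between the ends of the current edge is at most $\gamma_0g$, output a cycle of length at most $\gamma_0g+1$ through it and delete that cycle's edges. Otherwise insert the edge. The final graph has girth above $g$. For a suitable $g=O(\log m)$ it therefore has at most $5n'/4$ edges [22]. So the output cycles cover at least $m'/6$ edges, which gives the required number of cycles.

Give cost one to one arc of each cycle and cost zero to all other arcs of $G'$. Make this instance paired and apply Theorem 3. The signed sum of the resulting $x$ around each cycle is $\pm1$, so each cycle contains an arc with $x_e>0$. An optimal flow avoids all these arcs. Deleting one from each cycle thus preserves feasibility and lowers the cycle rank by $r/m^{o(1)}$. After $m^{o(1)}$ rounds, $G'$ is a forest. ∎

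**Proof of Corollary 2.** Assignment is a case of (a). Maximum flow is a case of (b), with a return arc of cost $-1$.

For shortest paths, a unit-capacity minimum-cost circulation reveals a negative cycle if one exists. Otherwise, send one unit from the source to every reachable vertex at minimum cost, with all capacities $n$. Every arc carrying flow is tight for the true distances. So a search in the support gives a shortest-path tree. ∎

**Notation.** Fix an integral optimum $x^*$ of (D), unknown to the algorithm. The algorithm gradually *frees* coordinates, and frees only coordinates on which $x^*$ vanishes. The remaining coordinates are *live* and form the set $A$.

Let $W_A$ be the projection of $W$ to $\mathbb R^A$. It is the cut space after deleting the free arcs, or the cycle space after contracting them. From now on vectors are restricted to $A$, and $u\equiv v$ means $u-v\in W_A$.

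We use three standard consequences of total unimodularity.

- **(F1)** If $\operatorname{supp}p$ supports no nonzero vector of $W_A$, then $\|p\|_\infty\le\|v\|_1$ for all $v\equiv p$.
- **(F2)** Each $w\in W_A$ extends to a vector of $W$ with entries bounded by $\|w\|_1$.
- **(F3)** If $a$ is integral and $a\not\equiv0$, then $\|v\|_1\ge1$ for all $v\equiv a$.

## 4. Compressing real vectors

Let $\sigma_k(a)$ be the least $\mu\ge0$ such that some $v\equiv a$ has $|v_e|\le\mu$ on all but at most $k$ coordinates.

**Lemma 4.** There are $\Gamma=m^{o(1)}$, $P=m^{O(1)}$ and a procedure $\mathrm{Compress}(a,N)$ with the following guarantee. Given a real vector $a$ with $|\operatorname{supp}a|\le N$, it returns $\hat a\equiv a$ such that

1. $|\operatorname{supp}\hat a|=O(N\log m)$ and $\|\hat a\|_\infty\le m\,\sigma_0(a)$;
2. all but at most $N/2$ entries satisfy $|\hat a_e|\le P\,\sigma_{N/\Gamma}(a)$.

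A call takes $Nm^{o(1)}$ amortized time, and freeing a coordinate takes $m^{o(1)}$.

For the cycle space this is immediate. Maintain the contracted vertices by union–find. Put the net inflow of $a$ at each contracted vertex, other than the root's, on one of its root arcs. All but $2k$ of these net inflows have absolute value at most $m\sigma_k(a)$.

For the cut space we first prove a static statement.

**Lemma 5.** Given real labels $a$ on a multigraph with $N'\le m$ edges, and $\xi\ge1/\mathrm{polylog}(m)$, we can compute potentials $y$ in $N'm^{o(1)}$ time with the following property. For every $k$, we have $|a+By|\le m^{O(1)}\sigma_k(a)$ on all but $\xi N'+km^{o(1)}$ edges.

**Proof.** Fix $y^*$ with $|a+By^*|\le\mu=\sigma_k(a)$ outside at most $k$ *bad* edges. Potentials do not affect loops, so we ignore them. Apply (T6) and consider one cluster, of volume $V_0>0$.

*Routing.* Let $K=2^{\lceil\sqrt{\log m}\rceil}$, and let $r$ be least with $K^r\ge V_0$. Spread the *tokens* $[K]^r$ evenly over the cluster's edge ends. We will join every two tokens that differ in exactly one coordinate by a path. By (T6), these pairs have a fractional routing whose congestion is at most a known bound $c=m^{o(1)}$.

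Following [23], route the pairs one at a time on approximate shortest paths from (T2), using lengths $(1+1/(2\gamma_0c))^{\text{load}}$. Rounding the lengths is absorbed in $\gamma_0$. Each pair raises the total edge length by at most its distance divided by $2c$. Distances only increase, and the fractional routing bounds their sum by $c$ times the current total length. So the total length at most doubles, and every load is $m^{o(1)}$.

Summing $-a$ along a path estimates the difference of $y^*$ between its ends. The error is at most $m\mu$ unless the path is *bad*, meaning that it contains a bad edge. Over all clusters there are at most $km^{o(1)}$ bad paths.

*Voting.* Suppose $o(i,j)$ estimates an unknown difference $h_i-h_j$ within $\nu$, for all but a fraction $f$ of the pairs in $[K]^2$. Choose $s$ minimizing the 90th percentile, over $(i,j)$, of
$$|o(i,j)+o(j,s)-o(i,s)|.$$
For each $i$, output the median over $j$ of $o(i,j)+o(j,s)$. We claim that, up to a common shift, all but a fraction $30f$ of the outputs are within $5\nu$ of $h_i$.

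We may assume $f\le1/30$. Averaging over $s$ shows that the chosen percentile is at most $3\nu$. Put $g_j=o(j,s)-h_j$. Then $|g_i-g_j|\le4\nu$ for at least $13/15$ of the pairs. So some $g_{i_0}$ is within $4\nu$ of at least $13/15$ of the $g_j$.

If at most a third of row $i$ is inaccurate, its median is therefore within $5\nu$ of $h_i+g_{i_0}$. At most a fraction $3f$ of the rows fail this condition. This proves the claim.

*Merging.* A level-$j$ *block* consists of the tokens with given last $r-j$ coordinates. We assign values to its tokens so that, up to a common shift, all but some *wrong* tokens are within $\mu_j=16^jm\mu$ of $y^*$. At level zero no token is wrong.

Consider $K$ sibling blocks of size $n_0$, with $w$ wrong tokens in total and $e$ bad paths between different siblings. Each two siblings are joined by a perfect matching of paths, and each such path estimates the difference of their shifts. The median estimate is accurate within $3\mu_j$ unless at least $n_0/2$ matched pairs involve a wrong token or a bad path. So the inaccurate fraction of ordered sibling pairs is $f\le4(w+e)/(n_0K)$.

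Align the siblings by voting. The error becomes at most $16\mu_j$, with at most $w+30fKn_0\le121(w+e)$ wrong tokens.

Since $r=O(\sqrt{\log m})$, the final error is $m^{1+o(1)}\mu$ and there are $km^{o(1)}$ wrong tokens in all. Give each vertex the median value of its tokens. A vertex has at least as many tokens as cluster edges, so the inaccurate vertices have total volume $km^{o(1)}$. Every other cluster edge that is not bad satisfies the stated bound. The algorithm never uses $k$, $\mu$ or $y^*$. ∎

**Proof of Lemma 4 for the cut space.** Maintain (T4) on the live graph. Let $S=\operatorname{supp}a$, and temporarily delete $S$. Call a member $X$ of the hierarchy *useful* if $|\partial X|$ is at most the number of ends of $S$-edges in $X$.

Let $Y$ consist of $S$ and the boundaries of all useful members. Then $|Y|=O(N\log m)$, and $Y$ is found by inspecting the members that contain ends of $S$. Contract all live edges outside $Y$ to obtain a multigraph $G_0$ with edge set $Y$. Its vertices are identified by temporarily deleting $Y$ from (T4).

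We show that contraction loses little. Let $|a+By|\le\mu=\sigma_k(a)$ outside a set $Z$ of at most $k$ edges. On each component of the live graph minus $S\cup Z$, the potential $y$ varies by at most $m\mu$. By (T4), these components are separated by a subfamily $\mathcal X$ with total boundary at most $2\gamma_0k$.

Call a vertex *spoiled* if it lies in a member of $\mathcal X$ that is not useful. At most $2\gamma_0k$ edges of $S$ have a spoiled end. Group the vertices by which useful members of $\mathcal X$ contain them. The unspoiled vertices of one group lie in a single component. Let $y'$ be constant on each group, equal to $y$ at an unspoiled vertex if there is one.

Then $y'$ is a potential on $G_0$. It is constant across all but $2\gamma_0k$ edges outside $S$. Hence $|a+By'|\le3m\mu$ on all but $5\gamma_0k$ edges.

Apply Lemma 5 to $G_0$ with $\xi|Y|\le N/4$, and take $k=N/\Gamma$ for a large enough $\Gamma=m^{o(1)}$. This gives $v\equiv a$ satisfying property 2.

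Finally, take a minimum spanning forest of $G_0$ for the weights $|v_e|$, and change potentials to make the vector zero on it. Every other entry becomes a signed sum around its fundamental cycle. This sum is at most $m|v_e|$ in absolute value, so property 2 survives with a larger $P$. It is also at most $m\sigma_0(a)$, because the cycle lifts to a simple cycle of the live graph. ∎

## 5. The barrier and two primitives

Let $U=m^{O(1)}$ be a power of two with $U\ge d_e+d_{e'}+2$ for every pair. Set
$$\zeta=\frac1{32m^3},\qquad \delta=\frac1{Um^2},\qquad x^\circ=x^*+\zeta\mathbf 1 .$$
For positive $z,u\in\mathbb R^A$, define
$$
\Phi(z)=\langle x^\circ,z\rangle-\sum_{e\in A}\ln z_e,\qquad
\operatorname{dist}(u,z)=\|\ln(u/z)\|_1,\qquad
\|a\|_z=\min_{v\equiv a}\|v/z\|_1 .
$$
If $\|w/z\|_\infty\le1/2$, then
$$
\Phi(z+w)\le\Phi(z)+\langle\nabla\Phi(z),w\rangle+\|w/z\|_2^2,\qquad
\operatorname{dist}(z+w,z)\le2\|w/z\|_1. \tag{1}
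$$

Call $z$ *$r$-centered* if $|\langle\nabla\Phi(z),w\rangle|\le r\|w/z\|_1$ for all $w\in W_A$. By linear programming duality, this is equivalent to the existence of a *certificate* $x\in x^\circ+W_A^\perp$ with $|x_ez_e-1|\le r$ for all live $e$. For $r\le1/2$, the pairing gives $0<x_e\le U$, and hence $z_e\ge1/(2U)$.

The next lemma supplies a factor $\gamma=O(\gamma_0^2)$ that is independent of $q$ and $\varepsilon$. We then choose
$$
H=\left\lceil\sqrt{\log m/\log\gamma}\right\rceil,\quad R=(2m)^{1/H},\quad q=(4000\gamma)^{-H-1},\quad\varepsilon=q^3 .
$$
All of $R$, $1/q$ and $1/\varepsilon$ are $m^{o(1)}$. Each operation on $z$ receives a *charge*, which is at least the distance that $z$ moves.

**Lemma 6.** Suppose $z$ and the input vectors stay polynomially bounded, and each operation starts with $z\ge1/(2U)$. We can maintain $z$ implicitly, with an explicit approximation $\bar z=(1\pm\varepsilon)z$, under the following operations.

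- **Center** moves $z$ to an equivalent $q$-centered point, keeping $z\ge1/(16U)$. If its charge is $T$, it lowers $\Phi$ by at least $(q/\gamma)T$ and takes $(1+T)m^{o(1)}$ time.
- **Step$(a)$** takes a nonzero $a\in(\delta/2)\mathbb Z^A$ and first returns a number $0\le C\le\gamma\|a\|_z$. Given an $O(\log m)$-bit dyadic $\theta\in(0,1]$, put $M=\theta C$. The operation then adds a vector $\lambda$ to $z$ and returns $a'\in(\delta/2)\mathbb Z^A$ with
$$
\lambda+a'\equiv\theta a,\quad \|\lambda/z\|_\infty\le\varepsilon,\quad
\|\lambda/z\|_1\le M,\quad \|a'/z\|_1\le M,\quad \varepsilon|\operatorname{supp}a'|\le M .
$$
Its charge is $2M$, and it takes $(|\operatorname{supp}a|+M)m^{o(1)}$ time.

Times are amortized. Freeing a coordinate takes $m^{o(1)}$ time.

**Proof.** Give live arcs length $1/\bar z_e$, rounded to $O(\log m)$ bits. Give free arcs a sufficiently small inverse polynomial length $\ell_0$.

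We use two copies of (T5), one for each operation, with $\varepsilon_0=\varepsilon/100$. The vector $z$ is the sum of their stored vectors and an explicit vector. Refreshing the reported coordinates keeps $|z_e-\bar z_e|\le3\varepsilon_0\bar z_e$.

*Center.* Use threshold $r=q/4$. Use gradient $d_e+\zeta-1/\bar z_e$ on live arcs and $d_e$ on free arcs. This represents $\nabla\Phi$ up to the error in $\bar z$, because $d-x^*\in W^\perp$ and $x^*$ vanishes on free arcs. Repeat the first applicable move below.

- If the least $\bar z_e$ is below $1/(8U)$, add $\bar z_e$ to the live members of its pair. This lowers $\Phi$ by at least $1/2$. Charge $2$.
- If (T5) exhibits $w$, add a dyadic multiple of $w$ whose length bound $s$ lies in $[q/(64\gamma_0),q/(32\gamma_0)]$. By (1), this lowers $\Phi$ by at least $sq/(8\gamma_0)$. Charge $2s$.

This terminates because $\Phi$ is bounded below. By (F2), extending a vector of $W_A$ to the free arcs at most doubles its length. So the final point is $q$-centered.

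*Step.* Let $k=|\operatorname{supp}a|$, and call the ends of the arcs in $\operatorname{supp}a$ terminals. The second copy of (T5) has threshold $1$ and zero gradients, except as described below. We compute a value $\nu$ and then add a vector $\Delta\equiv\theta a$ of length at most $2\gamma_0\theta\nu$. We do not refresh $\bar z$ during this addition.

In the cycle case, construct the terminal graph of (T2). Use (T1) to route the net inflows of $a$ in it at minimum total length $\nu$. With dynamic trees [24], decompose this flow into $km^{o(1)}$ terminal-to-terminal paths, recording their ends, amounts and lengths.

For a path from $u$ to $v$ of length $D$, temporarily insert an arc $(v,u)$ of length $D$ and gradient $-2D$. Some cycle now has ratio at most $-1$. So (T5) exhibits a closed walk which, after normalization, is a unit $u$–$v$ flow of length at most $2\gamma_0D$. Use it to send $\theta$ times the path's amount, in several additions if necessary.

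In the cut case, temporarily give the arcs of $\operatorname{supp}a$ length $\ell_0$. Take the tree of (T3), with lengths as capacities, and restrict it to the subtree spanning the terminals. Suppress nonterminal nodes of degree two, keeping the least capacity on each path. Dynamic trees produce this tree $\mathcal T$, with capacities $D_f$, in $km^{o(1)}$ time. Use (T1) to find
$$
\nu=\min_y\ \sum_{e\in\operatorname{supp}a}\frac{|a_e+(By)_e|}{\bar z_e}+\sum_{f=uv\in\mathcal T}D_f|y_u-y_v|,
$$
which is the dual of a circulation problem. Extending given terminal potentials to $\mathcal T$ costs at most $\gamma_0$ times as much as extending them to $G$. To see this, apply (T3) to their level sets and use that minimal minimum cuts are nested.

Attach a temporary copy of $\mathcal T$ to $G$ at the terminals, with very large polynomial lengths. For each edge $f$ in turn, suitably oriented, temporarily give $f$ length $D_f$ and gradient $-2D_f$. By (T3), some cut has ratio at most $-1$. So (T5) exhibits a cut through $f$ of length at most $2\gamma_0D_f$, which contains no other edge of $\mathcal T$. Shift this cut by $\theta$ times the difference of $y$ on $f$. Together, the shifts realize $\theta y$ on the terminals, up to a constant. Finally add $\theta a$ explicitly.

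In both cases, (F1) and (F2) give $\nu\le2\gamma_0\|a\|_z+m^{O(1)}\ell_0$. By (F3), $\|a\|_z$ is zero or at least an inverse polynomial. For small enough $\ell_0$, the value $\nu$ distinguishes these cases. If $a\equiv0$, take $C=0$ and $\Delta=0$. Otherwise take $C=16\gamma_0\nu$. Then $C\le\gamma\|a\|_z$ and $\|\Delta/z\|_1\le M/4$.

Now inspect $\operatorname{supp}a$ and the reported coordinates. If the new value at $e$ differs from $\bar z_e$ by more than $\varepsilon\bar z_e/2$, let $a'_e$ be that difference rounded to the grid, and subtract $a'_e$ from the new value. Set $a'_e=0$ elsewhere, so that $\lambda=\Delta-a'$.

On $\operatorname{supp}a'$ we have $|\lambda_e|\le\varepsilon z_e/4\le|\Delta_e|$. Elsewhere $|\lambda_e|=|\Delta_e|\le\varepsilon z_e$. The stated bounds follow. Finally, refresh the inspected coordinates.

All updates of $z$ are exact. They have a common denominator of $m^{o(1)}$ bits, namely a power of two times $\lceil\gamma_0\rceil!$. ∎

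## 6. Applying a sparse increment

The following procedure moves $z$ to a $q$-centered point equivalent to $z+a$.

> **Push$(a)$.** If $a=0$, run Center and return. Otherwise put $k=|\operatorname{supp}a|$, $\tau_0=0$ and $\theta_{-1}=1$. For $i=0,1,\dots$, while $\tau_i<1$:
>
> 1. Begin Step$(a)$ and obtain $C_i$. Let $\hat\theta_i\le1$ be the largest power of two with $\hat\theta_iC_i\le\varepsilon k/R$.
> 2. Complete the step with $\theta_i=\min\{\hat\theta_i,\,2\theta_{i-1},\,1-\tau_i\}$, obtaining $a'$. Write $M_i=\theta_iC_i$.
> 3. Call Push$(a')$, and set $\tau_{i+1}=\tau_i+\theta_i$.

Outermost calls start at $q$-centered points and have *height* $H$. A recursive call has height one less than its parent. Since $|\operatorname{supp}a'|\le k/R$, a call of height $h$ has support size less than $R^h$. Thus $a=0$ at height zero. At most $H$ steps occur between centerings, so every call starts at a $2q$-centered point.

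For $0\le h\le H$, put
$$\eta_h=q2^{-h},\qquad c_h=2q(400\gamma)^h,\qquad \kappa_h=\frac{q}{\gamma8^h}.$$
The choice of $q$ ensures
$$qc_h\le\kappa_h\le c_h\le1,\qquad 5\varepsilon/\eta_h\le c_h. \tag{2}$$

A *target* for a call of height $h$ starting at $z$ is a positive vector $u\equiv z+a/\eta_h$. Targets are used only in the analysis.

### Recursive calls inherit targets

Write $\eta=\eta_h$ and $\eta'=\eta_{h-1}=2\eta$. Let $z_i$ be the point at the start of iteration $i$, and put $\alpha_i=\eta\theta_i/(1-\eta\tau_i)$. Since $z_i\equiv z+\tau_ia$, we have
$$
\theta_ia\equiv\alpha_i(u-z_i),\quad \alpha_i\le\eta,\quad \alpha_{i+1}\le4\alpha_i,\quad
\sum_i\alpha_i\le2\eta,\quad \prod_i(1-\alpha_i)=1-\eta. \tag{3}
$$
The recursive call starts at $\tilde z=z_i+\lambda$. Define
$$
v=z_i-\frac{1-\eta'}{\eta'-\alpha_i}\lambda,\qquad
u'=\frac{\alpha_i}{\eta'}u+\Bigl(1-\frac{\alpha_i}{\eta'}\Bigr)v. \tag{4}
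$$
Then $|v-z_i|\le2|\lambda|/\eta'\le z_i/2$, so $u'>0$. Also
$$\eta'(u'-\tilde z)=\alpha_i(u-z_i)-\lambda\equiv a'.$$
So $u'$ is a target for the recursive call.

**Lemma 7.** Suppose an outermost call has a polynomially bounded starting point, input and target. Then all points and inputs during the call are polynomially bounded. The call terminates in $(1+k+T)m^{o(1)}$ time, where $T$ is its total charge.

**Proof.** Put $\Lambda(y)=\langle x^\circ,y\rangle$, so that $y_e\le\Lambda(y)/\zeta$. If $y$ is $2q$-centered with certificate $x$, and $y\equiv w\ge0$, then
$$\Lambda(y)=\langle x,y\rangle+\langle x^\circ-x,w\rangle\le2m+\Lambda(w).$$
Each $z_i$ is equivalent to a convex combination of $z$ and $u$. Hence $\Lambda(\tilde z)$ and $\Lambda(u')$ are at most $2(2m+\max\{\Lambda(z),\Lambda(u)\})$. Over $H\le\log m$ levels this remains polynomial.

Inside Center, $\Phi$ decreases and
$$\Lambda(z)/2-m\ln(2/\zeta)\le\Phi(z)\le\Lambda(z)+m\ln(16U). \tag{5}$$
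So $z$ stays polynomially bounded there too. The bound $\|a'/z\|_1\le M_i\le m$ controls the inputs.

It follows that $\hat\theta_i\ge m^{-O(1)}$. Every iteration except the last either doubles $\theta$ or has $M_i\ge\varepsilon k/(2R)$. So a call has $O(\log m)\bigl(1+R\sum_iM_i/(\varepsilon k)\bigr)$ iterations, and its own steps take $(k+\sum_iM_i)m^{o(1)}$ time. For a recursive call, $k$ is at most $1/\varepsilon$ times the charge of the step that created it. Summing over all calls proves the time bound. ∎

The main estimate says that a call with a large charge must end well below the chord from $\Phi(z)$ to $\Phi(u)$.

**Lemma 8.** Let a call of height $h$ have target $u$, support size $k$, starting point $z$, final point $z'$ and total charge $T$. Then
$$
\Phi(z')+\kappa_hT\le(1-\eta_h)\Phi(z)+\eta_h\bigl[\Phi(u)+c_h\operatorname{dist}(u,z)\bigr]+c_h\varepsilon k .
$$

**Proof.** Suppose first that $a=0$, so $u\equiv z$. Let $x$ certify that $z$ is $2q$-centered, and put $r=u/z$. Since $r_e-1\ge\ln r_e$,
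$$
\Phi(u)-\Phi(z)=\sum_e\bigl[x_ez_e(r_e-1)-\ln r_e\bigr]\ge-2q\operatorname{dist}(u,z).
$$
The claim now follows from the guarantee for Center.

For $a\ne0$ we use induction on $h$. Write $\eta',c',\kappa'$ for the parameters at height $h-1$. Let $T_i$ be the charge of iteration $i$, including its recursive call. Put
$$
L=\operatorname{dist}(u,z)+T,\qquad D_i=(1-\alpha_i)\Phi(z_i)+\alpha_i\Phi(u)-\Phi(z_{i+1}).
$$
By the triangle inequality, $\operatorname{dist}(u,z_i)\le L$ for all $i$.

*A lower bound on $D_i$.* The function $\Psi=\Phi+c'\operatorname{dist}(\cdot,\tilde z)$ is convex, because $c'\le1$. Apply the induction hypothesis with the target (4):
$$
\Phi(z_{i+1})+\kappa'(T_i-2M_i)\le(1-\eta')\Phi(\tilde z)+\alpha_i\Psi(u)+(\eta'-\alpha_i)\Psi(v)+c'M_i .
$$
We have $(1-\eta')\tilde z+(\eta'-\alpha_i)v=(1-\alpha_i)z_i$. So the linear terms in (1) cancel, and
$$
(1-\eta')\Phi(\tilde z)+(\eta'-\alpha_i)\Phi(v)\le(1-\alpha_i)\Phi(z_i)+5\varepsilon M_i/\eta' .
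$$
Also $\operatorname{dist}(z_i,\tilde z)\le2M_i$ and $\operatorname{dist}(v,z_i)\le4M_i/\eta'$. Hence
$$\alpha_i\operatorname{dist}(u,\tilde z)+(\eta'-\alpha_i)\operatorname{dist}(v,\tilde z)\le\alpha_iL+6M_i .$$
Combining these bounds with (2) gives
$$D_i\ge\kappa'T_i-c'\alpha_iL-10c'M_i. \tag{6}$$

*Each iteration pays for the next step.* Put $y=z_{i+1}$. For positive $w$, define
$$
\rho(w)=\|w/y-\mathbf 1\|_1,\qquad
\mathrm{Br}(w)=\sum_e\Bigl(\frac{w_e}{y_e}-1-\ln\frac{w_e}{y_e}\Bigr)\ge0 .
$$
Then $\rho(w)\le\mathrm{Br}(w)+\operatorname{dist}(w,y)$, and
$$\Phi(w)-\Phi(y)=\langle\nabla\Phi(y),w-y\rangle+\mathrm{Br}(w).$$
The point $y$ is $q$-centered and equivalent to $(1-\alpha_i)z_i+\alpha_iu$. Therefore
$$
\begin{aligned}
D_i&\ge(1-\alpha_i)\bigl[\mathrm{Br}(z_i)-q\rho(z_i)\bigr]+\alpha_i\bigl[\mathrm{Br}(u)-q\rho(u)\bigr]\\
&\ge-qT_i+\alpha_i\bigl[(1-q)\rho(u)-L\bigr].
\end{aligned}
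$$
In particular, $D_i+qT_i+\alpha_iL\ge0$. If there is a next iteration, then Lemma 6 and (3) give
$$M_{i+1}\le\gamma\alpha_{i+1}\rho(u)\le8\gamma(D_i+qT_i+\alpha_iL). \tag{7}$$

*Summation.* Let $\omega_i=\prod_{j>i}(1-\alpha_j)\in[1/2,1]$. Telescoping gives
$$D:=\sum_i\omega_iD_i=(1-\eta)\Phi(z)+\eta\Phi(u)-\Phi(z').$$
Summing (6) and (7) with these weights yields
$$
D\ge\frac{\kappa'T}2-2c'\eta L-10c'\sum_iM_i,\qquad
\sum_iM_i\le M_0+16\gamma(D+qT+2\eta L).
$$
Substitute the second inequality into the first:
$$
(1+160\gamma c')D\ge\frac{\kappa'T}2-160\gamma c'qT-322\gamma c'\eta L-10c'M_0 .
$$
Now $c_h=400\gamma c'$, $c_h\eta\le c_hq\le\kappa'/8$, and $M_0\le\varepsilon k$. So the right side is at least
$$\kappa'T/4-c_h\eta\operatorname{dist}(u,z)-c_h\varepsilon k.$$
The coefficient of $D$ lies in $[1,2]$. Hence $D\ge\kappa_hT-c_h\eta\operatorname{dist}(u,z)-c_h\varepsilon k$, as required. ∎

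## 7. Proof of Theorem 3

### Levels

Let $J=\log_2m+1$, $N_j=m/2^j$ and $a_0=b$. To *build level $j$*, for $0\le j<J$, compute $\mathrm{Compress}(a_j,N_j)$. Let $a_{j+1}$ consist of its $\lfloor N_j/2\rfloor$ entries of largest absolute value, and let $r_j$ be the rest. Record $\beta_j=\|r_j\|_\infty$. Then $a_J=0$, and
$$b\equiv a_j+\sum_{i<j}r_i\qquad(0\le j\le J). \tag{8}$$
This relation persists when coordinates are freed.

When more than $N_j/(2\Gamma)$ coordinates have been freed since level $j$ was built, we rebuild it and all deeper levels. Level $j$ triggers at most $2\Gamma m/N_j$ rebuilds, each costing $N_jm^{o(1)}$. So all builds take $m^{1+o(1)}$ time.

### Phases

Put $\delta_j=\delta(4P)^{j-J}$. Start with $t=0$ and $z=\mathbf 1/U$, and build all levels. While $\beta=\max_j\beta_j>0$, perform the following *phase*.

1. Set $t'=2^s/\beta$, where $s\ge0$ is the least integer for which $t'\ge2t$.
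2. Let $j$ be the least index with $t'\beta_j\ge\delta_j$. It exists because $t'\beta\ge1$.
3. Let $a$ be $(t'-t)\,\mathrm{Compress}(a_j,N_j)$, rounded to multiples of $\delta/2$.
4. Run Center and then Push$(a)$. Set $t=t'$.
5. Free every coordinate with $\bar z_e\ge6m$, and rebuild levels as required.

When $\beta=0$, use (T1) to return an integral feasible $x$ for (D) that vanishes on the free coordinates. This is an integer flow problem or an integer system of difference constraints.

**Lemma 9.** Each of the first $m^2$ phases has the following properties.

1. The boundedness assumptions of Lemmas 6 and 7 hold.
2. If step 4 has charge $T$, it changes $\Phi$ by at most $|\operatorname{supp}a|+2-\kappa_HT$.
3. Every freed coordinate has $x^*_e=0$.
4. At the end of the phase, $z\le7m$ and $t\,\sigma_0(b)\le8m$.

**Proof.** We use induction on the phases. If $s=0$, then (8) gives $t'\sigma_0(b)\le J$. Otherwise $t'<4t$. In either case, $t'\sigma_0(b)\le32m$.

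The choice of $j$ gives
$$t'\sum_{i<j}\beta_i\le2\delta_{j-1}\le\delta/2. \tag{9}$$
By (8), we therefore have $a\equiv(t'-t)b+\mathrm{err}$ with $\|\mathrm{err}\|_\infty\le\delta$. Lemma 4 gives $\|a\|_\infty=O(m^2)$.

The polyhedron $\{p\ge0:p\equiv b,\ \langle x^*,p\rangle=0\}$ contains the restriction of an optimum of (P). Let $p$ be one of its vertices. By (F1), $\|t'p\|_1\le32m^3=1/\zeta$.

Let $z$ be the point after Center, which is polynomially bounded by (5). With $\eta=\eta_H$, put
$$u_0=z+(t'-t)p/\eta,\qquad u=u_0+\mathrm{err}/\eta.$$
Since $z\ge1/(2U)$ and $\delta/\eta\le1/(4U)$, the vector $u$ is a polynomially bounded target. This proves property 1.

Let $\Psi=\Phi+c_H\operatorname{dist}(\cdot,z)$. Because $u_0\ge z$, $c_H\le1$ and $\langle x^*,p\rangle=0$,
$$\Psi(u_0)\le\Phi(z)+\zeta\|t'p\|_1/\eta\le\Phi(z)+1/\eta.$$
Between $u_0$ and $u$, the function $\Psi$ is $9U$-Lipschitz in each coordinate. So $\Psi(u)\le\Phi(z)+2/\eta$. Lemma 8 and the guarantee for Center now give property 2.

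After step 4 we have $z\equiv tp+w$, where $w$ is $\mathbf 1/U$ plus the accumulated errors. Thus $\|w\|_\infty\le2/U$. Let $x$ be a certificate for $z$. Then
$$
\langle x^\circ,z\rangle=\langle x,z\rangle+\langle x^\circ-x,\,tp+w\rangle
\le2m+\zeta\|tp\|_1+U\|w\|_1\le5m .
$$
A freed coordinate has $z_e>5m$. Since $x^*$ is integral, this forces $x^*_e=0$. The remaining coordinates have $z_e\le7m$, and $tb\equiv z-w$. This proves properties 3 and 4. ∎

**Lemma 10.** There are $O(m\log^2m)$ phases, and the supports of their vectors $a$ have total size $m^{1+o(1)}$.

**Proof.** Consider a phase with scale $t'$ that chooses level $j$, and put $k=N_j/\Gamma$. Let $\sigma$ be the value of $\sigma_k(b)$ at the time level $j$ was last built. The levels $i<j$ have not changed since then. So Lemma 4 and (8) give
$$\beta_j\le P\Bigl(\sigma+\sum_{i<j}\beta_i\Bigr). \tag{10}$$
With (9), this implies $t'\sigma\ge\delta_j/P-2\delta_{j-1}\ge\delta_{-1}=2^{-O(\log^2m)}$.

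Suppose at most $k$ coordinates are freed between that build and the end of a phase of scale $t''$. Treat these coordinates as the $k$ exceptions in the definition of $\sigma$. Lemma 9 then gives $\sigma\le8m/t''$. If the algorithm stops at that point, then $b\equiv0$ and we get $\sigma=0$.

The scale at least doubles in each phase. So the number of coordinates freed since the build must exceed $k$ within the next $O(\log^2m)$ phases, and no later than termination. At most $k/2$ were freed before the present phase, since otherwise the level would have been rebuilt.

Thus more than $N_j/(2\Gamma)$ coordinates, and in particular at least one, are freed in the $O(\log^2m)$ phases starting with this one. Each freed coordinate is counted by $O(\log^2m)$ phases. So the algorithm stops after $O(m\log^2m)$ phases, well within the range of Lemma 9. The chosen values $N_j$ sum to $O(\Gamma m\log^2m)$, and Lemma 4 bounds the supports. ∎

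### Correctness

At termination, (8) gives $b\equiv0$. So the original vector $b$ is a vector of $W$ plus a vector supported on the free coordinates. Hence all solutions of (D) that vanish on the free coordinates have the same value. By Lemma 9, $x^*$ is one of them. The returned solution therefore exists and is optimal.

### Running time

Initially $\Phi=O(m\log m)$, and by (5) we always have $\Phi\ge-O(m\log m)$. Freeing a coordinate raises $\Phi$ by at most $\ln z_e=O(\log m)$. Summing property 2 of Lemma 9 and using Lemma 10 gives
$$
\kappa_H\,T_{\rm total}\le O(m\log m)+\sum_{\rm phases}\bigl(|\operatorname{supp}a|+2\bigr)=m^{1+o(1)} .
$$
Since $1/\kappa_H=m^{o(1)}$, Lemmas 4, 6 and 7 bound the total time by $m^{1+o(1)}$.

### Operations on reals

Reals occur only in Compress and in steps 1–3. Compress uses sums, differences and comparisons, and multiplies the size of the integer coefficients by $m^{O(1)}$. Every vector it produces comes from the original $b$ through at most $J+1$ applications. So the coefficients have $O(\log^2m)$ bits.

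Each scale is stored as the pair $(s,\beta)$. Inequality (10) holds for every level. At the start of a phase, the corresponding $\sigma$ satisfies $t\sigma\le8m$, by Lemma 9 and the rebuilding rule. Hence $t\beta\le8m(P+1)^J$, and so $s=O(\log^2m)$.

Comparing two scales, and approximating the product of a scale and a real to the required precision, therefore take $\mathrm{polylog}(m)$ doublings, subtractions and comparisons, by binary long division. This completes the proof of Theorem 3. ∎
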